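\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}{Conjecture}

\title{Rational norm one tori and solvable extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the finite separable extensions $K/k$ with solvable Galois
closure for which the torus $\N_{K/k}(x)=1$ is a rational variety over $k$.
They are the tensor products of cyclic and odd dihedral extensions of pairwise
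coprime degrees. For all other solvable extensions the torus is not even
stably rational. Hence Voskresenskii's conjecture, that stably rational tori
are rational, holds for this class. It follows that the conjecture holds for
the norm one torus of every Galois extension, where the stably rational cases
were listed by Endo and Miyata in 1975. The main step is a birational product
formula for the norm one torus of a tensor product. The same argument shows
that $\SL_1(D)$ is a rational variety for every central simple algebra $D$ of
index $6$.
\end{abstract}

\section{Introduction and results}\label{sec:intro}

\subsection{Norm one tori}\label{subs:tori}

Let $k$ be a field and let $K$ be an \'etale $k$-algebra of degree $n$, for
example a separable field extension. The {\em norm one torus} $T_K$ is the
hypersurface $\N_{K/k}(x)=1$ in the affine space $K$. It is an algebraic torus
of dimension $n-1$. We write $X\approx Y$ if the varieties $X$ and $Y$ are
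birational over $k$. A variety $X$ is {\em rational} if
$X\approx \Aff^{\dim X}$, and {\em stably rational} if $X\times\Aff^j$ is
rational for some $j\geq 0$. Thus $T_K$ is rational when the general element
of norm $1$ can be written, in exactly one way, in terms of $n-1$ free
parameters.

The basic example is a cyclic extension. If $\sigma$ generates the Galois
group, then by Hilbert's Theorem 90 the map $y\mapsto\sigma(y)/y$ identifies
an open subset of the projective space $\mathbb P(K)$ with $T_K$. So $T_K$ is
rational, and one would like to know which other extensions share this
property.

Most work on this question concerns stable rationality, which can be read off
from the character lattice. Endo and Miyata~\cite{EM} (see also~\cite{CTS})
proved that for a Galois extension with group $G$, the torus $T_K$ is stably
rational if and only if $G$ is cyclic or
\begin{equation}\label{eq:EM}
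G=\langle\sigma,\tau \mid \sigma^m=\tau^\ell=1,\
\tau\sigma\tau^{-1}=\sigma^{-1}\rangle,
\qquad m\geq3,\quad \ell \text{ even},\quad \gcd(m,\ell)=1 .
\end{equation}
Endo~\cite{E} treated several classes of non-Galois extensions. Hoshi and
Yamasaki~\cite{HY,HY2} examined extensions of small degree and of prime
degree. Hasegawa, Kanai and Oki~\cite{HKO} dealt with \'etale algebras split
by a nilpotent extension, and Florence, Hoshi and Yamasaki~\cite{FHY} recently
studied norm one tori of tensor products.

The lattice criterion does not say whether the extra factor $\Aff^j$ is
needed. Voskresenskii~\cite[p.~68]{V} conjectured that it never is, that is,
that every stably rational torus is rational. This is known in dimension at
most three~\cite{V,Ku}, and Lemire~\cite{L} proved it in dimension four apart
from ten cases. As far as we know, for norm one tori it had not been decided
even for the groups~(\ref{eq:EM}).

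\subsection{Fractions}\label{subs:fractions}

For a finite dimensional $k$-algebra $R$ we denote by $R^\times$ the algebraic
group of its units. One of the few general rationality results for tori is due
to Klyachko~\cite{Kl}: if $E$ and $F$ are \'etale algebras of coprime degrees,
then the quotient $(E\otimes F)^\times/E^\times F^\times$ is rational. The
case of a quadratic $F$ goes back to Voskresenskii and Klyachko~\cite{VK}.

Florence and van Garrel~\cite{FG} found an explicit proof of this theorem,
based on the following idea. Suppose that $U$ and $W$ are subspaces of $R$
with $U+W=R$ and $U\cap W=k$. For a general $x\in R$ the space $U\cap xW$ is
then a line. So $x$ is a fraction $uw^{-1}$ with $u\in U$ and $w\in W$, and
the pair $(u,w)$ is unique up to a common scalar. If $R=E\otimes F$, and $U$
is an $E$-module while $W$ is an $F$-module, then $E^\times$ acts on the
numerator only and $F^\times$ on the denominator only.

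We use their idea. It is contained in Lemma~\ref{lemma:slice} and
Lemma~\ref{lemma:pair} below, which we prove in the generality we need. What
we add is that the equation $\N(x)=1$ separates in these coordinates into one
norm equation for $E$ and one for $F$, and that both can be solved rationally.

\subsection{Results}\label{subs:results}

\paragraph{Solvable extensions.}
We call a separable field extension {\em odd dihedral} if its degree $m\geq3$
is odd and the group of its Galois closure is dihedral of order $2m$. Our main
theorem holds over an arbitrary field $k$.

\begin{thm}\label{thm:main}
Let $K/k$ be a finite separable field extension whose Galois closure has a
solvable Galois group. The following are equivalent.
\begin{enumerate}[(i)]
\item $T_K$ is rational.
\item $T_K$ is stably rational.
\item $K\cong K_1\otimes\cdots\otimes K_r$, where the extensions $K_i/k$ have
pairwise coprime degrees and each of them is cyclic or odd dihedral.
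\end{enumerate}
\end{thm}

For Galois extensions no solvability assumption is needed.

\begin{cor}\label{cor:galois}
Let $K/k$ be a finite Galois extension with group $G$. Then $T_K$ is rational
if and only if $G$ is cyclic or of the form~(\ref{eq:EM}). In particular,
$T_K$ is rational whenever it is stably rational.
\end{cor}

The parametrizations come from the following product formula, which puts no
condition on the Galois groups.

\begin{thm}\label{thm:product}
Let $k$ be infinite, and let $E$ and $F$ be \'etale $k$-algebras of coprime
degrees $a$ and $b$. Then
\begin{equation*}
T_{E\otimes F}\approx T_E\times T_F\times\Aff^{(a-1)(b-1)} .
\end{equation*}
\end{thm}

\paragraph{Central simple algebras.}
For a central simple $k$-algebra $D$ let $\SL_1(D)$ be the group of elements
of reduced norm $1$. It is classical that this variety is rational when $D$
has index at most $3$. Merkurjev~\cite{M} showed, in characteristic different
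from $2$, that it is not rational when the index is divisible by $4$. In
Section~\ref{sec:csa} we settle the case of index $6$.

\begin{thm}\label{thm:sl}
Let $A$ be a quaternion algebra and $B$ a central simple algebra of odd degree
$b$ over $k$. Then
\begin{equation*}
\SL_1(A\otimes B)\approx\SL_1(B)\times\Aff^{3b^2}.
\end{equation*}
Moreover, $\SL_1(D)$ is rational for every central simple algebra $D$ of
index $6$.
\end{thm}

Our results do not cover all non-Galois extensions with a non-solvable
closure. We discuss these in Section~\ref{sec:remarks}.

\section{Proofs}\label{sec:proofs}

\subsection{Separating the norm equation}\label{subs:separate}

In this subsection $A$ and $B$ are $k$-algebras which are either both \'etale
or both central simple. We assume that their degrees $a$ and $b$ are coprime,
and we view them as subalgebras of $R=A\otimes B$. We write $\N_A$, $\N_B$,
$\N_R$ for the norms in the \'etale case and for the reduced norms in the
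central simple case. Their kernels $G_A$, $G_B$, $G_R$ are smooth connected
algebraic groups. The form $\N_A$ is homogeneous of degree $a$, the form
$\N_B$ is homogeneous of degree $b$, and
\begin{equation}\label{eq:norms}
\N_R(e)=\N_A(e)^b \quad (e\in A), \qquad \N_R(f)=\N_B(f)^a\quad (f\in B).
\end{equation}

An {\em admissible pair} consists of a left $A$-submodule $U\subseteq R$ and a
left $B$-submodule $W\subseteq R$ such that $U+W=R$ and $U\cap W=k$. Let
$H=(A^\times\times B^\times)/\Gm$, where $\Gm$ is embedded diagonally. The
class $[e,f]\in H$ acts on $R$ by $x\mapsto exf^{-1}$. Finally, put
\begin{equation*}
d=\dim R+1-\dim A-\dim B=(\dim A-1)(\dim B-1).
\end{equation*}

\begin{lemma}\label{lemma:slice}
Suppose that an admissible pair exists. Then there are a non-empty open set
$S\subseteq\Aff^d$ and a morphism $z:S\to R^\times$ such that
\begin{equation*}
H\times S\to R^\times,\qquad ([e,f],s)\mapsto e\,z(s)f^{-1}
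\end{equation*}
is an open immersion.
\end{lemma}

\begin{proof}
Let $(U,W)$ be admissible. As $A$ is semisimple, its copy $A\cdot1$ is a
direct summand of $U$. So there is an $A$-linear map $\lambda:U\to A$ with
$\lambda(1)=1$. In the same way there is a $B$-linear map $\mu:W\to B$ with
$\mu(1)=1$. For $x\in R^\times$ consider the linear map
\begin{equation*}
\rho_x:U\oplus W\to R,\qquad (u,w)\mapsto u-xw .
\end{equation*}
We have $\dim U+\dim W=\dim R+1$. Hence, on the open set where $\rho_x$ is
surjective, its kernel is a line that depends regularly on $x$. Let $\Omega$
be the open subset where this line is spanned by a pair $(u,w)$ for which $w$,
$\lambda(u)$ and $\mu(w)$ are units. By admissibility $1\in\Omega$. The
identity
\begin{equation*}
\rho_{exf^{-1}}(eu,fw)=e\,\rho_x(u,w)
\end{equation*}
shows that $\Omega$ is stable under $H$.

The product $\lambda^{-1}(1)\times\mu^{-1}(1)$ is an affine space of dimension
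$d$. Let $S$ be the open set of its points $(u,w)$ for which $w$ is a unit and
$uw^{-1}\in\Omega$. It contains $(1,1)$. Put $z(u,w)=uw^{-1}$. The map in the
statement then takes values in $\Omega$. Its inverse sends $x\in\Omega$ to
\begin{equation*}
\Bigl([\lambda(u),\mu(w)],\ \bigl(\lambda(u)^{-1}u,\ \mu(w)^{-1}w\bigr)\Bigr),
\end{equation*}
where $(u,w)$ spans the kernel of $\rho_x$. This expression does not change
when $(u,w)$ is multiplied by a scalar, so it defines a morphism on $\Omega$.
\end{proof}

Next we restrict these coordinates to the elements of norm $1$.

\begin{prop}\label{prop:separate}
If an admissible pair exists, then $G_R\approx G_A\times G_B\times\Aff^d$.
\end{prop}

\begin{proof}
Take $S$ and $z$ from Lemma~\ref{lemma:slice}, and let $c=\N_R\circ z$. This
is an invertible function on $S$. By~(\ref{eq:norms}), an open subset of $G_R$
is isomorphic to the subvariety $Y$ of $H\times S$ given by
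\begin{equation}\label{eq:one}
\N_A(e)^b\,c=\N_B(f)^a .
\end{equation}
Choose integers $p,q$ with $pa+qb=1$, and let $Y'$ be the subvariety of
$A^\times\times B^\times\times S$ given by
\begin{equation}\label{eq:two}
\N_A(e)=c^{-q},\qquad \N_B(f)=c^{p}.
\end{equation}
Since~(\ref{eq:two}) implies~(\ref{eq:one}), there is a natural map $Y'\to Y$.
We claim that it is an isomorphism. For a solution of~(\ref{eq:one}) put
\begin{equation*}
\xi=\N_A(e)\,c^{q},\qquad \eta=\N_B(f)\,c^{-p},\qquad t=\xi^p\eta^q .
\end{equation*}
Equation~(\ref{eq:one}) says that $\xi^b=\eta^a$. Therefore
$t^a=\xi^{pa+qb}=\xi$ and $t^b=\eta^{pa+qb}=\eta$, so $(e/t,f/t)$
satisfies~(\ref{eq:two}). Multiplying $e$ and $f$ by a common scalar
multiplies $t$ by the same scalar. Thus $(e/t,f/t)$ depends only on $[e,f]$
and $s$, and we obtain a morphism $Y\to Y'$. As $t=1$ on $Y'$, it is the
required inverse.

Now let $M=k(S)$ and regard $z$ as a unit of $R_M=R\otimes M$. We show that
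$c\in M^\times$ is a norm both from $A_M$ and from $B_M$. In the \'etale case
this follows from the transitivity of the norm:
\begin{equation*}
c=\N_A\bigl(\N_{R/A}(z)\bigr)=\N_B\bigl(\N_{R/B}(z)\bigr).
\end{equation*}
In the central simple case we use that the group of reduced norms of a central
simple algebra is generated by the norms from its finite splitting
fields~\cite[Section~2.6]{GS}. The Brauer classes of $A_M$ and $B_M$ have
coprime orders, so a field that splits $R_M$ splits both of them. Hence the
reduced norm $c$ of $z$ is a reduced norm from $A_M$ and from $B_M$.

It follows that~(\ref{eq:two}) has a solution over $M$. Multiplication by this
solution identifies the generic fibre of $Y'\to S$ with $(G_A\times G_B)_M$.
In particular $Y$ is not empty, so it is dense in the irreducible variety
$G_R$. We conclude that $G_R\approx Y'\approx G_A\times G_B\times S$.
\end{proof}

\subsection{Admissible pairs in \'etale algebras}

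\begin{lemma}\label{lemma:pair}
Let $k$ be infinite, and let $E$ and $F$ be \'etale $k$-algebras of coprime
degrees $a,b\geq2$. Then $R=E\otimes F$ has an admissible pair.
\end{lemma}

\begin{proof}
Choose $0\leq r\leq b-1$ with $ar\equiv-1\pmod b$ and define $s$ by
$ar+bs=ab-1$. Then $0\leq s\leq a-1$. We look for an $E$-linear map
$\varphi:R\to E^r$ and an $F$-linear map $\psi:R\to F^s$, both vanishing at
$1$, such that
\begin{equation*}
(\varphi,\psi):R/k\to E^r\oplus F^s
\end{equation*}
is bijective. The kernels of such maps form an admissible pair. The pairs
$(\varphi,\psi)$ vanishing at $1$ form a vector space over $k$, and
bijectivity means that a determinant does not vanish. As $k$ is infinite, it
is enough to find a suitable pair over an algebraic closure of $k$.

There $R$ is the space of $a\times b$ arrays with entrywise multiplication.
The algebra $E$ scales the rows and $F$ scales the columns. By a {\em row
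form} we mean a linear form in the entries of a single row whose coefficients
add up to zero, and we define {\em column forms} likewise. To give
$(\varphi,\psi)$ is to give an indexed family of $r$ row forms for each row
and $s$ column forms for each column. We have to make these $ab-1$ forms
linearly independent.

Choose the family so that each of its subfamilies has the largest possible
rank. This can be done, since it amounts to finitely many non-empty open
conditions. These largest possible ranks are invariant under permutations of
the rows and of the columns. The row forms of the family are independent,
because different rows involve different entries and $r\leq b-1$. The same
holds for the column forms. Let $\Sigma$ be the span of the whole family.

Suppose that the family is dependent. A non-trivial relation must involve both
a row form and a column form. So some row has a form whose removal does not
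change $\Sigma$, and by the invariance of the ranks every row has one. Replace
this form by an arbitrary row form $\theta$ of the same row. The new family
spans $\Sigma+\langle\theta\rangle$, and its rank is at most $\dim\Sigma$ by
maximality. Hence $\theta\in\Sigma$. Thus $\Sigma$ contains all row forms, and
for the same reason it contains all column forms. An array annihilated by all
of these is constant. Therefore $\dim\Sigma=ab-1$, contrary to the assumed
dependence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
There is nothing to prove if $a=1$ or $b=1$. Otherwise combine
Lemma~\ref{lemma:pair} and Proposition~\ref{prop:separate}.
\end{proof}

\subsection{Odd dihedral extensions}

A twisted form of Hilbert's Theorem 90 identifies the norm one torus of an odd
dihedral extension with one of the quotients considered in~\cite{VK,Kl}.

\begin{prop}\label{prop:dihedral}
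If $E/k$ is odd dihedral, then $T_E$ is rational.
\end{prop}

\begin{proof}
The field $k$ has a non-abelian Galois extension, so it is infinite. Let
$m=[E:k]$ and let $L$ be the Galois closure of $E$. Its group is generated by
an element $\sigma$ of order $m$ and an involution $\tau$ fixing $E$, with
$\tau\sigma\tau=\sigma^{-1}$. The fixed field $F$ of $\sigma$ is quadratic,
and $L=E\otimes F$. For $x\in L^\times$ put
\begin{equation*}
y=\frac{x}{\tau(x)},\qquad \pi(x)=\frac{\sigma(y)}{\sigma^{-1}(y)} .
\end{equation*}
From $\tau(y)=y^{-1}$ we see that $\tau$ fixes $\pi(x)$, and clearly
$\prod_{i}\sigma^i(\pi(x))=1$. So $\pi$ is a homomorphism $L^\times\to T_E$.

Fix an embedding $\iota$ of $L$ into a separable closure of $k$. Over that
field the torus $L^\times$ has the coordinates $x_i=\iota\sigma^i(x)$ and
$x_i'=\iota\sigma^i\tau(x)$ for $i\in\Z/m\Z$. In these coordinates $\pi$ is
the composition
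\begin{equation*}
(x_i,x_i')_i\ \longmapsto\ (y_i)_i=(x_i/x_i')_i\ \longmapsto\
(y_{i+1}/y_{i-1})_i .
\end{equation*}
The first map identifies $L^\times/E^\times$ with $\Gm^m$, and it sends
$F^\times$ onto the diagonal. Since $2$ generates $\Z/m\Z$, the second map
identifies $\Gm^m$ modulo the diagonal with the group of vectors whose entries
have product $1$. Hence $\pi$ induces an isomorphism
$L^\times/E^\times F^\times\cong T_E$. By Lemma~\ref{lemma:pair} and
Lemma~\ref{lemma:slice}, this quotient has an open subset isomorphic to
$S\subseteq\Aff^{m-1}$.
\end{proof}

\subsection{The structure of the stably rational cases}

It remains to show that condition (iii) of Theorem~\ref{thm:main} is
necessary. This is a question about permutation groups. For a non-empty finite
set $X$ with an action of a finite group $G$, let $I_X$ be the kernel of the
augmentation map $\Z[X]\to\Z$. We call $X$ {\em good} if there is an exact
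sequence of $G$-lattices
\begin{equation}\label{eq:good}
0\to Q'\to Q\to I_X\to0
\end{equation}
in which $Q$ and $Q'$ have bases permuted by $G$. If $X$ is the Galois set of
an \'etale algebra $K$, then $I_X$ is the cocharacter lattice of $T_K$. The
standard criterion~\cite{CTS,V} says that $T_K$ is stably rational if and only
if $X$ is good.

A good set clearly stays good for every subgroup of $G$. We also need
quotients.

\begin{lemma}\label{lemma:quotient}
Let $X$ be a good transitive $G$-set and let $N$ be a normal subgroup of $G$.
Then the set $X/N$ of $N$-orbits is good for the image of $G$ in $\Sym(X/N)$.
\end{lemma}

\begin{proof}
Replacing $N$ by the kernel of the action on $X/N$ does not change the orbits,
so we may assume that the image is $G/N$. We have $H^1(N,Q')=0$, and
thus~(\ref{eq:good}) stays exact on taking $N$-invariants. The orbit sums give
bases of $Q^N$ and $(Q')^N$ permuted by $G/N$. All $N$-orbits on $X$ have the
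same size, so $(I_X)^N\cong I_{X/N}$.
\end{proof}

We rely on two known results. The first is part of the classification of
Hasegawa, Kanai and Oki~\cite{HKO}, which extends work of Endo.

\begin{thm}[\cite{HKO}]\label{thm:HKO}
Let $K_1,\dots,K_r$ be finite separable extensions of a field, none of which
embeds into another. Suppose that the compositum of their Galois closures has
a $p$-group $P$ as its Galois group, and that $T_{K_1\times\cdots\times K_r}$
is stably rational. Then either $r=1$ and $P$ is cyclic, or $p=r=2$ and $P$ is
dihedral of order at least $4$.
\end{thm}

Here the Klein four-group counts as dihedral. The second result is due to Endo
and Miyata~\cite[Theorem~2.3]{EM} for regular actions and to
Endo~\cite[Theorem~3.1]{E} for the others.

\begin{thm}[\cite{EM,E}]\label{thm:endo}
Let $G$ act faithfully and transitively on a good set, and suppose that all
Sylow subgroups of $G$ are cyclic. Then $G$ is cyclic or of the
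form~(\ref{eq:EM}). In particular, $G$ has a cyclic subgroup of index at
most~$2$.
\end{thm}

We apply Theorem~\ref{thm:HKO} in the following form.

\begin{cor}\label{cor:pgroup}
Let a $p$-group $P$ act faithfully on a good set $X$, with all orbits of the
same size. Then either $P$ is cyclic and acts freely, or $p=2$, the group $P$
is dihedral, and the point stabilizers form exactly two conjugacy classes.
\end{cor}

\begin{proof}
Realize $P$ as a Galois group over some field, and let $K$ be the \'etale
algebra corresponding to $X$. If a field $L$ occurs twice as a factor of $K$,
the substitution $(x,x')\mapsto(xx',x')$ shows that
$T_K\cong T_{K'}\times L^\times$, where $K'$ is obtained by deleting one of
the two factors. So we may delete repeated factors without losing stable
rationality. The remaining factors are non-isomorphic and have equal degrees,
and Theorem~\ref{thm:HKO} applies to them. If $r=1$ and $P$ is cyclic, then
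all stabilizers coincide, so they are trivial by faithfulness.
\end{proof}

Recall that a finite group is {\em supersolvable} if it has a chain of normal
subgroups with cyclic factors.

\begin{lemma}\label{lemma:supersolvable}
A solvable group $G$ that acts faithfully and transitively on a good set $X$
is supersolvable.
\end{lemma}

\begin{proof}
We use induction on $|X|$, the case $|X|=1$ being trivial. Let $V$ be a
minimal normal subgroup of $G$. It is an elementary abelian $p$-group, and its
orbits have a common size greater than $1$. By Corollary~\ref{cor:pgroup},
either $|V|=p$, or $V$ is a four-group with exactly two distinct point
stabilizers. In the second case these stabilizers have order $2$ and are
permuted by $G$. The third subgroup of order $2$ is then normal in $G$, which
contradicts minimality. So $|V|=p$, and $V$ acts freely.

Let $V'$ be the kernel of the action of $G$ on $X/V$, and let $C$ be the
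centralizer of $V$ in $V'$. On each $V$-orbit, an element of $C$ commutes with
the regular cyclic group $V$, and so it acts there as an element of $V$. Thus
$C$ is an elementary abelian $p$-group with the same orbits as $V$.
Corollary~\ref{cor:pgroup} gives $C=V$, or else $p=2$ and $|C|=4$. Moreover,
$V'/C$ embeds into the cyclic group $\Aut(V)$. Hence
$1\leq V\leq C\leq V'$ is a chain of normal subgroups of $G$ with cyclic
factors. Finally, $G/V'$ is supersolvable by Lemma~\ref{lemma:quotient} and
induction.
\end{proof}

\begin{prop}\label{prop:subfield}
Let $K/k$ be as in Theorem~\ref{thm:main}, and suppose that $T_K$ is stably
rational. Let $p^\nu>1$ be the largest power of a prime $p$ dividing $[K:k]$.
Then $K$ contains a cyclic or odd dihedral extension of $k$ of degree $p^\nu$.
\end{prop}

\begin{proof}
Let $G$ be the group of the Galois closure and $X$ the transitive $G$-set
corresponding to $K$. The intermediate fields of $K/k$ correspond to the
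quotients of $X$. By Lemma~\ref{lemma:supersolvable}, $G$ is supersolvable. We
use the Sylow tower property of such groups: the Sylow subgroup for the
largest prime divisor of the order is normal. Applying it repeatedly, we find
a normal Hall subgroup $O$ of $G$ for the set of primes greater than $p$.

Put $X_1=X/O$ and let $G_1$ be the image of $G$ in $\Sym(X_1)$. The set $X_1$
is good by Lemma~\ref{lemma:quotient}, and the $p$-part of $|X_1|$ is still
$p^\nu$. The largest prime dividing $|G_1|$ is $p$, so $G_1$ has a normal
Sylow $p$-subgroup $P$. The $P$-orbits on $X_1$ have equal size, and their
number divides $[G_1:P]$. So each of them has size $p^\nu$.

If $p=2$, then $G_1=P$ is transitive, and the point stabilizers form a single
conjugacy class. By Corollary~\ref{cor:pgroup}, $G_1$ is cyclic, and $X_1$
gives the required subfield.

Now let $p$ be odd. By Corollary~\ref{cor:pgroup}, $P$ is cyclic of order
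$p^\nu$. By the Schur--Zassenhaus theorem its centralizer in $G_1$ is
$P\times N$, where $N$ has order prime to $p$. The subgroup $N$ is
characteristic in this centralizer, hence normal in $G_1$. Then
\begin{equation*}
G_2=G_1/N\cong P\rtimes C,
\end{equation*}
where $C$ acts faithfully on $P$ and is cyclic of order dividing $p-1$. The
size of $X_2=X_1/N$ is divisible by $p^\nu$, so the point stabilizers in $G_2$
have order prime to $p$. The kernel of the action of $G_2$ on $X_2$ is
therefore a normal subgroup of order prime to $p$. Such a subgroup centralizes
$P$, and so it is trivial.

By Lemma~\ref{lemma:quotient} and Theorem~\ref{thm:endo}, $G_2$ has a cyclic
subgroup of index at most $2$. This subgroup contains $P$ and centralizes it,
so it equals $P$. Hence $G_2$ is cyclic of order $p^\nu$ or dihedral of order
$2p^\nu$. In either case a point stabilizer of $X_2$ lies in a conjugate of
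$C$. So $X_2$ maps onto $G_2/C$, and this quotient gives the required
subfield.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (i) implies (ii). If (ii) holds, Proposition~\ref{prop:subfield}
provides one subfield for each prime dividing $[K:k]$. Their degrees are
pairwise coprime and have product $[K:k]$, so $K$ is their tensor product.
This gives (iii).

Assume (iii). If $k$ is finite, then $K/k$ is cyclic, and (i) follows from
Hilbert's Theorem 90. If $k$ is infinite, then each $T_{K_i}$ is rational, by
Hilbert's Theorem 90 or by Proposition~\ref{prop:dihedral}. Applying
Theorem~\ref{thm:product} $r-1$ times, we obtain (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:galois}]
If $T_K$ is stably rational, then $G$ is cyclic or of the form~(\ref{eq:EM})
by the theorem of Endo and Miyata quoted in Subsection~\ref{subs:tori}. For
the converse we only need to consider~(\ref{eq:EM}). The fixed field $F$ of
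$\sigma$ is cyclic of degree $\ell$. The fixed field $E$ of $\tau$ has degree
$m$, and its Galois closure has the dihedral group $G/\langle\tau^2\rangle$.
As $m$ and $\ell$ are coprime, $K=E\otimes F$. So $T_K$ is rational by the
implication from (iii) to (i) in Theorem~\ref{thm:main}.
\end{proof}

Note that the proof of Corollary~\ref{cor:galois} does not use
Theorem~\ref{thm:HKO}.

\section{Reduced norms of central simple algebras}\label{sec:csa}

Proposition~\ref{prop:separate} also covers central simple algebras, but
Lemma~\ref{lemma:pair} does not. When one factor is a quaternion algebra, an
admissible pair can be written down directly.

\begin{proof}[Proof of Theorem~\ref{thm:sl}]
As $b$ is odd, $r=(b^2-1)/4$ is an integer. Choose a $k$-linear surjection
$B\to A^r$ with kernel $k$, and extend it to a map of left $A$-modules
$\varphi:A\otimes B\to A^r$. Let $U=\ker\varphi$ and $W=B$. Then $U\cap W=k$,
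and $U+W=A\otimes B$ because $\varphi(W)=A^r$. So
Proposition~\ref{prop:separate} gives
\begin{equation*}
\SL_1(A\otimes B)\approx\SL_1(A)\times\SL_1(B)\times\Aff^{3(b^2-1)} .
\end{equation*}
The variety $\SL_1(A)$ is a smooth affine quadric of dimension $3$ with a
rational point, hence it is rational. This proves the first statement.

Now let $D$ have index $6$. Then $D\cong M_t(D_0)$, where $D_0=A\otimes B$ for
division algebras $A$ and $B$ of degrees $2$ and $3$. We recall why $\SL_1(B)$
is rational. The function field $M$ of its variety of maximal tori is purely
transcendental over $k$, and $\SL_1(B)$ has the same function field as its
generic maximal torus over $M$ (see~\cite{BS} and~\cite[Section~4]{V}). Since
$B_M$ is a division algebra, this torus is $T_L$ for a separable cubic field
extension $L/M$. Such an extension is cyclic or odd dihedral, so $T_L$ is
rational over $M$. By the first statement, $\SL_1(D_0)$ is rational.

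Finally, a general element of $M_t(D_0)$ is uniquely the product of a lower
unitriangular matrix, a diagonal matrix with entries
$x_1,\dots,x_t\in D_0^\times$, and an upper unitriangular matrix. It has
reduced norm $1$ exactly when $x_1\cdots x_t\in\SL_1(D_0)$. Therefore
$\SL_1(D)$ is birational to the product of $\SL_1(D_0)$, of
$(D_0^\times)^{t-1}$ and of an affine space, and so it is rational.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\paragraph{Non-solvable extensions.}
Hoshi and Yamasaki~\cite{HY} proved that $T_E$ is stably rational when $E/k$
is a quintic extension whose Galois closure has group $A_5$. Its rationality
is one of the cases left undecided in~\cite{L}, and we cannot decide it
either. In the Appendix we show that $T_E\times\Aff^6$ is rational. If $K$ is
as in Theorem~\ref{thm:main}(iii), of degree $n\geq3$ prime to $5$, then
Theorem~\ref{thm:product} gives
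$T_{E\otimes K}\approx T_E\times\Aff^{5(n-1)}$, and this variety is rational.
So there are rational norm one tori with non-solvable Galois groups, and the
equivalence of (i) and (iii) does need the solvability hypothesis.

\paragraph{Several norm conditions.}
Theorem~\ref{thm:product} can be iterated because its input and its output are
tori of the same kind. This fails for the torus of elements of
$E_1\otimes E_2\otimes E_3$ that have norm $1$ to each of the three algebras
$E_i\otimes E_j$. For cyclic extensions of degrees $2$, $3$ and $5$ this is
the eight-dimensional torus considered in cryptography~\cite{RS}. Our argument
says nothing about its rationality.

\paragraph{Other degrees.}
The construction in Section~\ref{sec:csa} gives an admissible pair whenever
$a^2$ divides $b^2-1$. We expect that the resulting product formula does not
depend on this congruence.

\begin{conjecture}
If $A$ and $B$ are central simple algebras of coprime degrees $a$ and $b$,
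then $\SL_1(A\otimes B)\approx\SL_1(A)\times\SL_1(B)\times
\Aff^{(a^2-1)(b^2-1)}$.
\end{conjecture}

By Proposition~\ref{prop:separate} it would be enough to find an admissible
pair.

\section{Appendix}

\subsection{Quintic extensions with group \texorpdfstring{$A_5$}{A5}}

\begin{prop}
Let $E/k$ be a separable quintic extension whose Galois closure has group
$A_5$. Then $T_E\times\Aff^6$ is rational.
\end{prop}

\begin{proof}
Call a lattice {\em monomial} if the Galois group permutes one of its bases up
to sign. A torus with a monomial character lattice is a product of Weil
restrictions of one-dimensional tori. It is therefore rational, and its first
Galois cohomology group over any extension of $k$ is annihilated by $2$.

Let $e_1,\dots,e_5$ be the standard basis of $\Z^5$, and let $v$ be their sum.
The character lattice of $T_E$ is $J=\Z^5/\Z v$. The map $u\mapsto u\wedge v$
gives an exact sequence
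\begin{equation}\label{eq:wedge}
0\to J\to\textstyle\bigwedge^2\Z^5\to\bigwedge^2J\to0 .
\end{equation}
The middle term is monomial. We show that the last term is monomial too.

Its dual is the lattice of integral cycles in the complete graph on
$\{1,\dots,5\}$. Recording the coefficients of the six oriented edges $[ij]$
with $1\leq i<j\leq4$ identifies this lattice with $\Z^6$. The $A_5$-orbit of
the oriented pentagon $51234$ consists of the pentagons $51234$, $51342$,
$51423$, $52143$, $52314$, $53124$ and their reverses. (These are the six
faces of the Poincar\'e dodecahedral space.) Their coordinates are
\begin{align*}
p_1&=[12]+[23]+[34], & p_2&=[13]+[34]-[24], & p_3&=[14]+[23]-[24],\\
p_4&=[14]-[12]-[34], & p_5&=[14]+[23]-[13], & p_6&=[12]+[24]-[13].
\end{align*}
Their integral span contains $[13]=p_1+p_4-p_5$ and $[24]=p_1+p_4-p_3$. Using
$p_2$, $p_6$, $p_1$ and $p_3$ in turn, it also contains $[34]$, $[12]$, $[23]$
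and $[14]$. So the six pentagons form a basis that $A_5$ permutes up to sign,
and the dual basis shows that $\bigwedge^2J$ is monomial.

Thus~(\ref{eq:wedge}) corresponds to an exact sequence of tori
$1\to T''\to T'\to T_E\to1$, where $T'$ and $T''$ have monomial character
lattices of ranks $10$ and $6$. The equivariant map $\bigwedge^2\Z^5\to J$
given by $e_i\wedge e_j\mapsto e_i-e_j$ sends $u\wedge v$ to $5u$. Hence the
fifth power map of $T_E$ lifts to $T'$. For $M=k(T_E)$, the image of the
connecting homomorphism $T_E(M)\to H^1(M,T'')$ is then annihilated by $5$. It
is also annihilated by $2$, so it is trivial. The generic point of $T_E$
therefore lifts to $T'$, and we obtain
$\Aff^{10}\approx T'\approx T_E\times T''\approx T_E\times\Aff^6$.
\end{proof}

\end{document}
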